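\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_3}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Triple linking and 3-handles in $\Z/2$-homology balls]{Triple linking and 3-handles in $\Z/2$-homology balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the analogue of the slice-ribbon conjecture for $\Z/2$-homology 3-spheres is false. There are 3-manifolds which bound smooth $\Z/2$-homology 4-balls, but which bound no rational homology ball without 3-handles, and no topological rational homology ball with trivial second homology. The least number of 3-handles can be any positive integer. The 4-manifolds are constructed from a free action of $\Z/3$ on the surface of genus four. The obstruction combines the mod 3 triple cup product with Casson--Gordon signatures.
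\end{abstract}

\maketitle

\section{Introduction}

The double cover of the 4-ball branched along a slice disk is a $\Z/2$-homology ball. If the disk is ribbon, the cover has a handle decomposition without 3-handles. These two facts have been basic tools in the study of Fox's slice-ribbon problem \cite{Fox} since the work of Casson and Gordon in the 1970s \cite{CG1, CG2}.

They lead to a version of the problem that makes no reference to knots. As in \cite{DLVW}, call a smooth rational homology 4-ball {\em ribbon} if it can be built from handles of index at most 2.

\begin{question*}
Suppose a closed 3-manifold bounds a smooth $\Z/2$-homology ball. Does it bound a ribbon rational homology ball?
\end{question*}

The answer is yes for lens spaces, by Lisca's solution of the slice-ribbon problem for 2-bridge knots \cite{Lisca}. If $\Z/2$ is replaced by $\Q$, the answer is no. Fintushel and Stern \cite{FS} showed that the Brieskorn sphere $\Sigma(2,3,7)$ bounds a smooth rational homology ball, and Akbulut and Larson \cite{AL} extended this to infinite families. In these examples 3-handles are forced by a nonzero Rokhlin invariant, so the manifolds bound no smooth $\Z/2$-homology ball. They are closely related to Kawauchi's rationally slice knots \cite{Kawauchi}, which are constructed using orientation-reversing involutions. As far as we know, all earlier examples in which a rational homology ball must have 3-handles depend on 2-torsion in its homology; compare the discussion of knots in $\Z/2$-homology balls in \cite{Levine}.

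There is also a version of the question in the topological category. A ribbon ball $V$ satisfies $H_2(V;\Z)=0$; equivalently, $H_1(\partial V;\Z)\to H_1(V;\Z)$ is onto. One may ask whether a 3-manifold that bounds a topological rational homology ball always bounds one with this property. The Brieskorn spheres above do, since they bound contractible topological manifolds \cite{Freedman}. Stees \cite{Stees} showed that the triple torsion linking form of Freedman and Krushkal \cite{FK} gives an obstruction to bounding a ball with $H_2=0$. To answer the question, an obstruction has to be realized by a manifold that does bound a ball.

We show that both versions have a negative answer.

\begin{theorem}\label{thm: main}
For every $n\geq 1$ there is a closed oriented 3-manifold $M_n$ with $H_1(M_n;\Z)\cong(\Z/3)^{2n}\oplus(\Z/9)^{2n}$ and with the following properties.
\begin{enumerate}
\item[(a)] $M_n$ bounds a smooth 4-manifold whose reduced homology groups are finite 3-groups, and which has a handle decomposition with exactly $n$ 3-handles. In particular, $M_n$ bounds a smooth $\Z/2$-homology ball.
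\item[(b)] Every topological rational homology ball $V$ with $\partial V=M_n$ satisfies
\[ \dim_{\F}\big(H_2(V;\Z)\otimes\F\big)\geq n. \]
Hence $H_1(M_n;\Z)\to H_1(V;\Z)$ is not onto, and every handle decomposition of $V$ has at least $n$ 3-handles.
\end{enumerate}
\end{theorem}

Lower bounds on the total number of 1- and 3-handles in a rational homology ball were obtained from Casson--Gordon signatures by Aceto, Golla and Lecuona \cite{AGL}. Theorem \ref{thm: main} bounds the number of 3-handles alone, and the bound is attained.

A cobordism from $Y$ to $Y'$ is called ribbon if it is obtained from $Y\times I$ by attaching 1- and 2-handles.

\begin{corollary}\label{cor: hyperbolic}
There are infinitely many closed hyperbolic 3-manifolds $M$ which bound a smooth $\Z/2$-homology ball, but no topological rational homology ball with $H_2=0$. No 3-manifold admits ribbon rational homology cobordisms both to such an $M$ and to $S^3$.
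\end{corollary}

Theorem \ref{thm: main} and its corollary are proved in Section \ref{sec: proof}. The homology balls come from the following construction, which may be viewed as an order three counterpart of Kawauchi's. Regard the surface $\Sigma$ of genus four as a torus with three handles, and let $g\colon\Sigma\to\Sigma$ be the fixed point free rotation of order three that permutes the handles.

\begin{theorem}\label{thm: construction}
Let $B$ be any compact connected oriented 3-manifold with $\partial B=\Sigma$. The twisted double $M(B)=B\cup_g -B$ bounds a smooth 4-manifold $W(B)$, built with a single 3-handle, with the following property. If $M(B)$ is a homology sphere over a field $\Bbbk$ of characteristic different from 3, then $W(B)$ is a homology ball over $\Bbbk$, and $H_2(W(B);\Z)\cong\Z/3$.
\end{theorem}

The construction is given in Section \ref{sec: construction}. In Section \ref{sec: example} we choose $B$ so that the mod 3 triple cup product of $M(B)$ is nonzero on the characters that extend over $W(B)$. By Section \ref{sec: triple}, no ball with $H_2=0$ has the same group of extending characters. The other possible groups are excluded by tying knots with large signatures into $B$. This last step is a standard method in knot concordance, see for example \cite{Litherland, KL}; the facts that it requires are recalled in Section \ref{sec: signatures}.

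The manifolds $M_n$ are not double branched covers of knots, so our results do not decide the slice-ribbon conjecture itself. They also leave open the Question above for integer homology spheres. We return to both points in Section \ref{sec: questions}.

\medskip
{\bf Convention.} Manifolds are compact and oriented, and 4-manifolds are topological unless they are said to be smooth. Homology and cohomology have integer coefficients when no others are indicated.

\section{Characters and Casson--Gordon signatures}\label{sec: signatures}

The material in this section is classical. We include the proofs because we need statements that allow $H_2(V)\neq 0$.

A {\em character} on a space $X$ is an element of $H^1(X;\Q/\Z)=\Hom(H_1(X),\Q/\Z)$. We identify $\F$ with $\frac13\Z/\Z$, so that $H^1(X;\F)$ is the group of characters annihilated by 3.

Let $V$ be a rational homology 4-ball. Its boundary $M$ is a rational homology sphere. Set
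\[ \Lambda_V:=\operatorname{im}\big[H^1(V;\Q/\Z)\to H^1(M;\Q/\Z)\big],\qquad d(V):=\dim_{\F}\big(H_2(V)\otimes\F\big). \]
The linking form of $M$ identifies $\Lambda_V$ with the Lagrangian $\ker[H_1(M)\to H_1(V)]$.

\begin{lemma}\label{lem: duality}
We have $|\Lambda_V|^2=|H_1(M)|$, and
\[ d(V)=\dim H_3(V;\F)=\dim\ker\big[H^1(V;\F)\to H^1(M;\F)\big]. \]
\end{lemma}

\begin{proof}
Consider the exact sequence of finite groups
\[ 0\to H_2(V)\to H_2(V,M)\to H_1(M)\to H_1(V)\to H_1(V,M)\to 0. \]
By duality and universal coefficients, $|H_2(V,M)|=|H_1(V)|$ and $|H_1(V,M)|=|H_2(V)|$. Therefore the kernel and the image of $H_1(M)\to H_1(V)$ have the same order. Since $\Q/\Z$ is divisible, $\Lambda_V$ is the character group of the image. This proves the first statement.

The group $H_3(V)\cong H^1(V,M)$ is finite and torsion free, hence trivial. So $H_3(V;\F)\cong\operatorname{Tor}(H_2(V),\F)$, which has dimension $d(V)$. Finally, $H_3(V;\F)\cong H^1(V,M;\F)$, and this is the stated kernel because $M$ is connected.
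\end{proof}

In particular, a handle decomposition of $V$ has at least $d(V)$ 3-handles, and $H_1(M)\to H_1(V)$ is not onto if $d(V)>0$.

Now let $M$ be any closed 3-manifold and $\chi$ a character on $M$. Denote by $\C_\chi$ the local system with holonomy $e^{2\pi i\chi}$. For some $r\geq1$, the disjoint union of $r$ copies of $(M,\chi)$ bounds a 4-manifold $U$ with a character $\chi'$. The {\em Casson--Gordon signature} \cite{CG1, CG2} is
\[ \sigma(M,\chi):=\frac1r\big(\sign(U;\C_{\chi'})-\sign(U)\big). \]
The reduced topological bordism groups of a finite cyclic group are torsion, so the right hand side vanishes when $U$ is closed. By Novikov additivity, $\sigma(M,\chi)$ is independent of the choices, and $U$ may be a topological manifold. The invariant changes sign with the orientation of $M$ and is additive under connected sum.

The next estimate uses the comparison of twisted and mod $p$ Betti numbers that goes back to \cite{CG2, Gilmer}.

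\begin{lemma}\label{lem: bound}
Let $V$ be a rational homology ball with boundary $M$, and suppose $H_1(M)$ is a 3-group. Then for all $\chi\in\Lambda_V$,
\[ |\sigma(M,\chi)|\leq \dim H^1(M;\F)+2d(V). \]
\end{lemma}

\begin{proof}
The 3-primary part $\chi'$ of any extension of $\chi$ over $V$ is again an extension. Since $\sign(V)=0$, we have $|\sigma(M,\chi)|\leq\dim H_2(V;\C_{\chi'})$.

The manifold $V$ has the homotopy type of a finite complex. The cellular chain complex twisted by $\chi'$ is defined over $\Z[\zeta]$, where $\zeta\neq1$ is a root of unity whose order is a power of 3. The ring homomorphism $\Z[\zeta]\to\F$, $\zeta\mapsto1$, takes it to the ordinary mod 3 chain complex, and cannot increase the ranks of the boundary matrices. Writing $b_i=\dim H_i(V;\F)$, we get $\dim H_2(V;\C_{\chi'})\leq b_2$.

The Euler characteristic of $V$ is 1, so $b_2=b_1+b_3$. By Lemma \ref{lem: duality}, $b_3=d(V)$ and $b_1\leq\dim H^1(M;\F)+d(V)$.
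\end{proof}

For $x\in\frac19\Z/\Z$, write $x=j/9$ with $|j|\leq4$ and set $\|x\|:=|j|$. Thus $\|x\|=\|y\|$ if and only if $x=\pm y$.

Let $S^3_0(J)$ be the 0-surgery on a knot $J$, with the character that takes a meridian to $x$. Up to a universal sign, its Casson--Gordon signature is the Levine--Tristram signature of $J$ at $e^{2\pi ix}$ \cite[Lemma 3.1]{CG1}. For the torus knot $T(2,9)$ and $0\leq x\leq\frac12$, the latter starts at zero and has jumps of size 2, all of the same sign, at $\frac1{18},\frac3{18},\frac5{18},\frac7{18}$. Let $J_m$ be the connected sum of $m\geq1$ copies of $T(2,9)$. With the appropriate choice of handedness, it follows that
\begin{equation}\label{eq: torus knot}
\sigma(S^3_0(J_m),\chi)=2m\,\|x\|\qquad\text{if }\ \chi(\text{meridian})=x\in\tfrac19\Z/\Z.
\end{equation}

Let $E_m$ be the exterior of $J_m$, and let $E_{-m}:=-E_m$. Given a simple closed curve $\eta$ in the interior of a 3-manifold $M$, with tubular neighborhood $\nu$, choose an orientation-preserving identification $\partial E_m\cong\partial\nu$ that takes the longitude of the knot to the meridian of $\eta$. Replacing $\nu$ by $E_m$ gives a manifold $M(\eta,m)$; we say that it is obtained by {\em inserting} $E_m$ along $\eta$. The identification of boundaries extends to a homology equivalence $E_m\to\nu$. So there is a homology equivalence $M(\eta,m)\to M$ which is the identity outside $E_m$, and we use it to identify characters on the two manifolds.

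The following is a form of Litherland's satellite formula \cite{Litherland}. The cobordism in the proof is the one used in \cite{CHL}.

\begin{lemma}\label{lem: insertion}
If $M$ is closed and $9\chi=0$, then for every integer $m\neq0$,
\[ \sigma(M(\eta,m),\chi)=\sigma(M,\chi)+2m\,\|\chi(\eta)\|. \]
\end{lemma}

\begin{proof}
The closed manifold $Z=E_m\cup-\nu$ is $\pm S^3_0(J_{|m|})$, with the sign of $m$, and $\eta$ generates $H_1(Z)\cong\Z$. Glue $M\times I$ to $Z\times I$ along the two copies of $\nu\times\{1\}$. The result $U$ is a cobordism from $M\sqcup Z$ to $M(\eta,m)$, and $\chi$ extends over it.

With coefficients in either $\C$ or $\C_\chi$, the map $H_1(\nu)\to H_1(Z)$ is injective. Indeed, its source is zero if the holonomy along $\eta$ is nontrivial, and otherwise the coefficients are trivial on $Z$ and the map is an isomorphism. By the Mayer--Vietoris sequence, $H_2(U)$ with these coefficients is carried by $\partial U$. Both intersection forms of $U$ therefore vanish, and $\sigma(M(\eta,m),\chi)=\sigma(M,\chi)+\sigma(Z,\chi)$. Now apply \eqref{eq: torus knot}.
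\end{proof}

\section{Triple linking and 3-handles}\label{sec: triple}

For a closed 3-manifold $M$, consider the alternating trilinear form
\[ \tau(u,v,w):=\langle u\cup v\cup w,[M]\rangle\in\F,\qquad u,v,w\in H^1(M;\F). \]
When $H_1(M)$ has exponent 3, Niu \cite[Theorem A]{Niu} showed that $\tau$ agrees, under linking duality, with the triple torsion linking form of \cite{FK} wherever the latter is defined. In our examples the exponent is 9, and we work only with $\tau$.

The next lemma is a quantitative analogue of the vanishing theorems \cite[Theorem 1.2]{FK} and \cite[Theorem 3.1]{Stees}. For an abelian group $A$, let $A[3]$ be the subgroup annihilated by 3.

\begin{lemma}\label{lem: vanishing}
Let $V$ be a rational homology ball with boundary $M$. Then $\tau$ vanishes identically on a subspace of $\Lambda_V[3]$ of codimension at most $d(V)$.
\end{lemma}

\begin{proof}
Let $E\subset\Lambda_V[3]$ be the image of $H^1(V;\F)$. Since $[M]=0$ in $H_3(V)$, the form $\tau$ vanishes on $E$. Consider the exact sequence of finite groups
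\[ 0\to K\to H^1(V;\Q/\Z)\to\Lambda_V\to0. \]
The snake lemma for multiplication by 3 gives an injection $\Lambda_V[3]/E\to K/3K$. We have $\dim K/3K=\dim K[3]$, and this equals $d(V)$ by Lemma \ref{lem: duality}.
\end{proof}

The difference between $E$ and $\Lambda_V[3]$ is essential in what follows. A character of order 3 on $M$ may extend over $V$ without having an extension of order 3.

To apply Lemma \ref{lem: vanishing} to connected sums we need a fact from linear algebra. The proof is a leading term argument of the kind used by Sawin and Tao \cite{ST} for slice rank.

\begin{lemma}\label{lem: linear algebra}
Let $\tau$ be the direct sum of nonzero alternating trilinear forms on 3-dimensional vector spaces $\Delta_1,\dots,\Delta_n$. If $\tau$ vanishes identically on a subspace $E\subset\Delta_1\oplus\dots\oplus\Delta_n$, then $E$ has codimension at least $n$.
\end{lemma}

\begin{proof}
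Choose a basis of each $\Delta_i$ and give its three elements the integer weights $4^i$, $2\cdot4^i$, $-3\cdot4^i$. The $3n$ weights are distinct, and $\tau$ vanishes on any triple of basis vectors whose total weight is not zero.

Define the leading vector of $v\neq0$ to be the basis vector of greatest weight that has a nonzero coefficient in $v$. By Gaussian elimination, exactly $\dim E$ basis vectors occur as leading vectors of elements of $E$. If $\dim E>2n$, they include the whole basis of some $\Delta_i$. Choose $v_1,v_2,v_3\in E$ with these leading vectors, and expand $\tau(v_1,v_2,v_3)$ by trilinearity. The term formed by the three leading vectors is nonzero. Every other term has negative total weight and vanishes. So $\tau(v_1,v_2,v_3)\neq0$, a contradiction.
\end{proof}

\section{A construction of homology balls}\label{sec: construction}

We start with a model for the pair $(\Sigma,g)$. Write $S^1=\R/\Z$, and let $S=T'\#T''$ be the surface of genus two, where $T'=S^1\times S^1$ and $T''$ is a second torus. Let $f\colon S\to S^1$ be a smooth map that collapses the punctured copy of $T''$ to the origin of $T'$ and then projects to the first factor. Set
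\[ N:=S\times S^1=\partial(S\times D^2),\qquad \Sigma:=\{(x,\theta)\in N\,:\,3\theta=f(x)\}. \]
The projection $\Sigma\to S$ is a connected 3-fold covering, with deck transformation $g(x,\theta)=(x,\theta+\frac13)$. The surface $\Sigma$ is the connected sum of a torus $\widetilde T'$ covering $T'$ with three copies of $T''$. The map $g$ acts on $\widetilde T'$ by a translation and permutes the three copies.

The map $((x,\theta),s)\mapsto(x,\theta+s/3)$, for $0\leq s\leq 1$, identifies $N$ with the mapping torus of $g$:
\begin{equation}\label{eq: mapping torus}
N\cong\Sigma\times[0,1]\,\big/\,(y,1)\sim(g(y),0).
\end{equation}

\begin{definition}\label{def: W}
Given a connected 3-manifold $B$ with $\partial B=\Sigma$, let
\[ W(B):=(S\times D^2)\ \cup_{\Sigma\times[0,\frac12]}\ \big(B\times[0,\tfrac12]\big), \]
where $\Sigma\times[0,\frac12]$ is embedded in $N$ by \eqref{eq: mapping torus} and the corners are smoothed.
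\end{definition}

The boundary of $W(B)$ consists of $B^+:=B\times\{\frac12\}$ and $B^-:=B\times\{0\}$, joined by the product $\Sigma\times[\frac12,1]$. Absorbing the product into a collar, we see that $y\in\partial B^+$ is identified with $g(y)\in\partial B^-$. Orient $W(B)$ so that $B^+=B$; then $B^-=-B$, and
\[ \partial W(B)=B\cup_g-B=M(B). \]

\begin{proof}[Proof of Theorem \ref{thm: construction}]
Write $W=W(B)$ and $M=M(B)$. The manifold $B$ is obtained from a collar of $\Sigma$ by attaching 1-handles, 2-handles and a single 3-handle. Taking the product with an interval builds $W$ from $S\times D^2$ with handles of the same indices. Since $S\times D^2$ needs only handles of index at most 2, this gives the required decomposition.

The Euler characteristics of $S\times D^2$, $B$ and $\Sigma$ are $-2$, $-3$ and $-6$. So that of $W$ is
\begin{equation}\label{eq: euler}
-2-3+6=1.
\end{equation}
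The Mayer--Vietoris sequence of Definition \ref{def: W} contains
\[ H^2(S)\oplus H^2(B)\to H^2(\Sigma)\to H^3(W)\to0. \]
The first map is multiplication by $\pm3$ on $H^2(S)\cong\Z$. It is zero on $H^2(B)$, since $\Sigma$ bounds in $B$. Hence
\[ H_1(W,M)\cong H^3(W)\cong\Z/3. \]

Suppose $M$ is a homology sphere over $\Bbbk$. Since 3 is invertible in $\Bbbk$, we have $H_1(W,M;\Bbbk)=0$. It follows that $H_1(W;\Bbbk)=0$, and by duality that $H_3(W;\Bbbk)=0$. Now \eqref{eq: euler} gives $H_2(W;\Bbbk)=0$, so $W$ is a homology ball over $\Bbbk$. In particular $H_2(W)$ is finite, and it is then isomorphic to the torsion subgroup of $H^3(W)\cong\Z/3$.
\end{proof}

\begin{remark}\label{rem: three}
The same construction can be applied to a cyclic $p$-fold cover of a surface of genus $h$. The Euler characteristic of the result is $(p-2)(h-1)$. So it can produce a rational homology ball only when $p=3$ and $h=2$.
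\end{remark}

\section{An example}\label{sec: example}

\subsection{A Lagrangian in $H^1(\Sigma)$}
Denote the cup product pairing on $H^1(\Sigma)$ by a dot. The description of $\Sigma$ as a connected sum gives a symplectic basis
\[ z,\,w,\ \alpha_j,\,\beta_j\quad(j\in\Z/3),\qquad z\cdot w=\alpha_j\cdot\beta_j=1. \]
Here $z,w$ come from $\widetilde T'$, and $z$ is the class of the coordinate $\theta\colon\Sigma\to S^1$. The pairs $\alpha_j,\beta_j$ are the three copies of a fixed symplectic basis of $H^1(T'')$. They are indexed so that
\[ g^*z=z,\quad g^*w=w,\quad g^*\alpha_j=\alpha_{j+1},\quad g^*\beta_j=\beta_{j+1}. \]
Set $\alpha:=\alpha_0+\alpha_1+\alpha_2$ and $\beta:=\beta_0+\beta_1+\beta_2$.

Let $L\subset H^1(\Sigma)$ be the subgroup generated by
\begin{equation}\label{eq: L}
\begin{aligned}
\ell_1&=z+3\beta_1-3\beta_2, &\qquad \ell_3&=-\alpha_0+2\alpha_1+2\alpha_2,\\
\ell_2&=2\beta_0-\beta_1+2\beta_2, & \ell_4&=3w+\alpha_0-\alpha_2.
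\end{aligned}
\end{equation}
Clearly $\ell_1\cdot\ell_2=\ell_3\cdot\ell_4=0$. The remaining products
\[ \ell_3\cdot\ell_1=6-6,\quad \ell_3\cdot\ell_2=-2-2+4,\quad \ell_4\cdot\ell_1=-3+3,\quad \ell_4\cdot\ell_2=2-2 \]
also vanish. The coefficients of $z,\beta_1,\alpha_0,\alpha_2$ in \eqref{eq: L} form a matrix of determinant 1. Thus $L$ is a Lagrangian direct summand with basis $\ell_1,\dots,\ell_4$. Note that
\begin{equation}\label{eq: mod three}
\ell_1\equiv z,\qquad\ell_2\equiv-\beta,\qquad\ell_3\equiv-\alpha\pmod3.
\end{equation}

\begin{definition}
A 3-manifold $B$ with $\partial B=\Sigma$ is {\em admissible} if it has the integral homology of a handlebody of genus four, and the image of $H^1(B)\to H^1(\Sigma)$ is $L$.
\end{definition}

The group $\mathrm{Sp}(8,\Z)$ acts transitively on Lagrangian summands, and each of its elements is induced by a diffeomorphism of $\Sigma$ \cite[Chapter 6]{FM}. So there is an admissible handlebody. Inserting knot exteriors along curves in the interior preserves admissibility.

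\begin{lemma}\label{lem: homology}
If $B$ is admissible, then $H_1(M(B))\cong(\Z/3)^2\oplus(\Z/9)^2$, and the reduced homology groups of $W(B)$ are finite 3-groups.
\end{lemma}

\begin{proof}
Since $H^2(B)=0$, duality and the Mayer--Vietoris sequence give
\[ H_1(M(B))\cong H^2(M(B))\cong H^1(\Sigma)/(L+g^*L). \]
The pairing identifies $H^1(\Sigma)/L$ with $\Hom(L,\Z)$, so this group is presented by the matrix $(\ell_i\cdot g^*\ell_j)$. We have
\[
\begin{aligned}
g^*\ell_1&=z-3\beta_0+3\beta_2, &\qquad g^*\ell_3&=2\alpha_0-\alpha_1+2\alpha_2,\\
g^*\ell_2&=2\beta_0+2\beta_1-\beta_2, & g^*\ell_4&=3w-\alpha_0+\alpha_1,
\end{aligned}
\]
and therefore
\[ (\ell_i\cdot g^*\ell_j)=\begin{bmatrix}0&0&9&0\\0&0&-9&3\\9&0&0&0\\-9&3&0&0\end{bmatrix}. \]
Each of the two nonzero blocks presents $\Z/9\oplus\Z/3$. The second statement follows from Theorem \ref{thm: construction}, applied to all prime fields other than $\F$.
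\end{proof}

\subsection{Diagonal characters}
Let $B$ be admissible. Restriction to the boundary identifies the characters on $B$ with the subgroup $L\otimes\Q/\Z$ of $H^1(\Sigma;\Q/\Z)$. A character $\chi$ on $M(B)$ has restrictions $u^+,u^-$ to $B^+,B^-$. By the Mayer--Vietoris sequence, this identifies the characters on $M(B)$ with the pairs
\begin{equation}\label{eq: pairs}
(u^+,u^-),\qquad u^\pm\in L\otimes\Q/\Z,\qquad u^+=g^*u^-.
\end{equation}
Call $\chi$ {\em diagonal} if $u^+=u^-$, and let $\Delta$ be the group of diagonal characters. Inserting knot exteriors in $B$ changes neither the description \eqref{eq: pairs} nor the subgroup $\Delta$.

\begin{proposition}\label{prop: diagonal}
Let $B$ be admissible.
\begin{enumerate}
\item[(a)] If a character on $M(B)$ satisfies $u^+=-u^-$, then it is zero.
\item[(b)] $\Delta$ is a 3-dimensional subspace of $H^1(M(B);\F)$.
\item[(c)] The form $\tau$ is nonzero on $\Delta$.
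\end{enumerate}
\end{proposition}

\begin{proof}
{\em Proof of (a).} We have $g^*u^-=-u^-$. Since $g^3=1$, this gives $u^-=-u^-$. The order of $u^-$ is odd by Lemma \ref{lem: homology}, so $u^-=u^+=0$.

{\em Proof of (b).} By \eqref{eq: pairs}, $\Delta$ is the group of $g^*$-invariant elements $u=\sum \ell_i\otimes x_i$, $x_i\in\Q/\Z$. Invariance means that the coefficients of $\alpha_0,\alpha_1,\alpha_2$ in $u$ are equal, and so are those of $\beta_0,\beta_1,\beta_2$:
\[ -x_3+x_4=2x_3=2x_3-x_4,\qquad 2x_2=3x_1-x_2=-3x_1+2x_2. \]
These equations are equivalent to $x_4=0$ and $3x_1=3x_2=3x_3=0$. By \eqref{eq: mod three}, $\Delta$ has a basis consisting of the characters for which $u^+=u^-$ is the mod 3 reduction of $z$, $\alpha$ or $\beta$.

{\em Proof of (c).} We transfer the computation from $M(B)$ to $N=S\times S^1$. Let $\bar z\in H^1(N;\F)$ be the class of the coordinate $\theta$. Let $\bar\alpha,\bar\beta\in H^1(N;\F)$ be the pullbacks of the chosen basis of $H^1(T'')$ under $N\to S\to T''$. These three classes restrict on $\Sigma$ to the reductions of $z,\alpha,\beta$, and
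\begin{equation}\label{eq: product in N}
\langle\bar z\cup\bar\alpha\cup\bar\beta,[N]\rangle=\pm1.
\end{equation}

Consider the subspace
\[ P:=N\cup\big(B\times[0,\tfrac12]\big)\subset W(B). \]
Its two pieces meet in $\Sigma\times[0,\frac12]$. By \eqref{eq: mod three}, the reductions of $z,\alpha,\beta$ extend to mod 3 classes on $B$. By the Mayer--Vietoris sequence, $\bar z,\bar\alpha,\bar\beta$ extend to classes in $H^1(P;\F)$. The space $P$ contains $M(B)$, and the restrictions of the extended classes to $M(B)$ form the basis of $\Delta$ found in (b).

Orient $N$ as the boundary of $S\times D^2\subset W(B)$. The difference of the cycles $M(B)$ and $N$ is the boundary of $B\times[0,\frac12]$, so $[M(B)]=[N]$ in $H_3(P)$. Therefore the value of $\tau$ on this basis of $\Delta$ is given by \eqref{eq: product in N}.
\end{proof}

\begin{remark}
A character that extends over $W(B)$ is diagonal, since $W(B)$ contains the product $B\times[0,\frac12]$. Comparing orders gives $\Lambda_{W(B)}=\Delta$. So $\tau$ need not vanish on $\Lambda_V[3]$ when $H_2(V)\neq0$, and the bound in Lemma \ref{lem: vanishing} is attained. Here the characters given by $\alpha$ and $\beta$ extend over $W(B)$ with order 3. The one given by $z$ extends over $S\times D^2$ as the class of $f$ reduced mod 9, because the class of $f$ pulls back to $3z$ on $\Sigma$.
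\end{remark}

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}

Fix an admissible handlebody $B_0$ and a basis $e_1,\dots,e_4$ of $H_1(B_0)$. Choose disjoint simple closed curves $\eta_0,\dots,\eta_9$ in its interior representing the ten classes
\[ e_r\quad(1\leq r\leq4),\qquad e_r+e_s\quad(1\leq r<s\leq4). \]
Let $c$ be the maximum of $|\sigma(M(B_0),\chi)|$ over the finitely many characters $\chi$. Given $n\geq1$, choose an integer $m$ with
\begin{equation}\label{eq: m}
2m>n(c+6).
\end{equation}
For $1\leq i\leq n$, let $B_i$ be obtained from $B_0$ by inserting $E_{m_{ik}}$ along $\eta_k$ for all $0\leq k\leq 9$, where
\[ m_{ik}:=5^{10(i-1)+k}\,m. \]
Each $B_i$ is admissible. Define
\[ M_n:=M(B_1)\,\#\cdots\#\,M(B_n). \]
By Lemma \ref{lem: homology}, $H_1(M_n)\cong(\Z/3)^{2n}\oplus(\Z/9)^{2n}$. By the same lemma and Theorem \ref{thm: construction}, the boundary connected sum of $W(B_1),\dots,W(B_n)$ has the properties stated in part (a).

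A character on $M_n$ is a tuple $\chi=(\chi_1,\dots,\chi_n)$, where $\chi_i=(u_i^+,u_i^-)$ is a character on $M(B_i)$. All of them take values in $\frac19\Z/\Z$. Let $\Delta_i$ be the group of diagonal characters on $M(B_i)$.

\begin{lemma}\label{lem: forcing}
If $V$ is a rational homology ball with $\partial V=M_n$ and $d(V)\leq n$, then $\Lambda_V=\Delta_1\oplus\dots\oplus\Delta_n$.
\end{lemma}

\begin{proof}
The two copies $B_0^\pm$ of $B_0$ in $M(B_0)$ have opposite orientations. So $M(B_i)$ is obtained from $M(B_0)$ by inserting $E_{m_{ik}}$ along $\eta_k\subset B_0^+$ and $E_{-m_{ik}}$ along $\eta_k\subset B_0^-$, for all $k$. Regard $\chi_i$ as a character on $M(B_0)$, and set
\[ \delta_{ik}:=\|u_i^+(\eta_k)\|-\|u_i^-(\eta_k)\|,\qquad D:=\sum_{i,k}5^{10(i-1)+k}\,\delta_{ik}\in\Z. \]
Lemma \ref{lem: insertion} and additivity under connected sum give
\[ \sigma(M_n,\chi)=\sum_{i=1}^n\sigma(M(B_0),\chi_i)+2mD. \]

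Suppose $\chi\in\Lambda_V$. Since $\dim H^1(M_n;\F)=4n$, Lemma \ref{lem: bound} gives $|\sigma(M_n,\chi)|\leq6n$. Hence $2m|D|\leq n(c+6)$, and $D=0$ by \eqref{eq: m}. The powers of 5 in the sum are distinct and $|\delta_{ik}|\leq4$, so all $\delta_{ik}$ vanish. This means that
\begin{equation}\label{eq: up to sign}
u_i^+(\eta_k)=\pm u_i^-(\eta_k)\qquad\text{for all }i,k.
\end{equation}

Next we show that for fixed $i$ the sign can be chosen independently of $k$. Write $a_r=u_i^-(e_r)$ and $u_i^+(e_r)=\varepsilon_ra_r$, where $\varepsilon_r=\pm1$. If $\varepsilon_r\neq\varepsilon_s$, then \eqref{eq: up to sign} for the class $e_r+e_s$ reads $a_r-a_s=\pm(a_r+a_s)$. So $2a_r=0$ or $2a_s=0$, and one of $a_r,a_s$ is zero. Thus $\varepsilon_r$ is the same for all $r$ with $a_r\neq0$, and $u_i^+=u_i^-$ or $u_i^+=-u_i^-$. In the second case $\chi_i=0$ by Proposition \ref{prop: diagonal}(a). In both cases $\chi_i\in\Delta_i$.

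We have shown that $\Lambda_V\subset\Delta_1\oplus\dots\oplus\Delta_n$. Both groups have order $27^n$, by Lemma \ref{lem: duality} and Proposition \ref{prop: diagonal}(b).
\end{proof}

To prove part (b), suppose that $V$ is a rational homology ball with $\partial V=M_n$ and $d(V)<n$. By Lemma \ref{lem: forcing},
\[ \Lambda_V[3]=\Delta_1\oplus\dots\oplus\Delta_n. \]
The form $\tau$ of a connected sum is the direct sum of the forms of the summands, and it is nonzero on each $\Delta_i$ by Proposition \ref{prop: diagonal}(c). Lemma \ref{lem: vanishing} provides a subspace of codimension less than $n$ on which $\tau$ vanishes. This contradicts Lemma \ref{lem: linear algebra}, so $d(V)\geq n$. The remaining statements in (b) follow from Lemma \ref{lem: duality}. \qed

\begin{proof}[Proof of Corollary \ref{cor: hyperbolic}]
By a theorem of Myers \cite{Myers}, every closed oriented 3-manifold is smoothly integer homology cobordant to a hyperbolic one. Apply this to $M_n$ and call the result $M$. Attaching an integer homology cobordism to the boundary of a 4-manifold does not change its homology. So $M$ bounds a smooth $\Z/2$-homology ball, and $d(V)\geq n$ for every rational homology ball $V$ bounded by $M$. Different values of $n$ give different groups $H_1(M)$.

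Suppose $C_1,C_2$ are ribbon rational homology cobordisms from $Y$ to $S^3$ and from $Y$ to $M$. Turning the handle decompositions upside down shows that $\pi_1(S^3)\to\pi_1(C_1)$ and $\pi_1(M)\to\pi_1(C_2)$ are onto. By van Kampen's theorem, $\pi_1(M)$ then surjects onto the fundamental group of the rational homology ball $V=D^4\cup-C_1\cup C_2$. This gives $d(V)=0$, a contradiction.
\end{proof}

\section{Questions}\label{sec: questions}

We end with three problems that the arguments above do not settle.

\subsection{}
Theorem \ref{thm: construction} also applies to integer homology spheres. For the Lagrangian summand with basis
\[ \alpha_0,\quad w+\alpha_2,\quad \beta_1,\quad z+\beta_2, \]
the presentation matrix in the proof of Lemma \ref{lem: homology} is unimodular. So for every homology handlebody $B$ with this Lagrangian, $M(B)$ is an integer homology sphere which bounds a smooth $\Z/2$-homology ball with first homology $\Z/3$. Do all of these manifolds bound smooth integer homology balls? One that does not would be a nontrivial element in the kernel of the map from the integer to the $\Z/2$-homology cobordism group. The corresponding question for knots, whether a knot that is slice in a $\Z/2$-homology ball must be slice, is discussed in \cite{Levine}.

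\subsection{}
By Remark \ref{rem: three}, the construction is specific to the prime 3. Given a prime $p\geq5$, is there a 3-manifold that bounds rational homology balls, all of which have $p$-torsion in $H_2$? We do not know of any rational homology ball $V$ and prime $p\geq 5$ for which the mod $p$ triple cup product is nonzero on the elements of order $p$ in $\Lambda_V$.

\subsection{}
The covering involution of the double branched cover of a knot preserves the orientation and acts by $-1$ on first homology. Hence $\tau=0$ for such a manifold, and our obstruction does not apply to it. Can the double branched cover of a knot bound a smooth $\Z/2$-homology ball but no ribbon one? If the knot were slice, it would be a counterexample to the slice-ribbon conjecture.

\end{document}
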